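# Non-Singular Equations for Quantum Polygonal Billiards: the $n$-th Level of a Rational Polygon in Cube Root Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pisani recast the Green's function of a triangular billiard as the solution of non-singular integral equations. At wavenumber $k$ the norm of his kernel grows with $k$, and solving the discretised equations takes of order $k^3$ operations. We obtain, for every polygon, an exact non-singular equation whose kernel is smaller than any prescribed power of $1/k$. Its construction involves one sparse, positive definite linear system. When the angles are rational multiples of $\pi$, this system can be set up and solved in $O(k^{2/3+\varepsilon})$ bit operations, fewer than there are wavelengths along the boundary. The $n$-th level, correctly numbered, is then found to any fixed power of $1/n$ in $O(n^{1/3+\varepsilon})$ bit operations. For arbitrary angles the effort is $O(k^{2+\varepsilon})$, or $O(k^{1.59})$ with fast matrix multiplication. No assumption is made about level spacings or the classical dynamics.

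## 1 Introduction

This paper concerns the work needed to find one highly excited level of a non-integrable billiard. We first recall how that question is tied to the choice of integral equation.

### 1.1 The need for non-singular equations

The usual boundary integral equation for a polygon has a kernel which is not square integrable at the corners. Pisani [1] removed this defect for triangles by expanding about the Green's function of the wedge, so that Fredholm's theory applies. Okada, Shudo, Tasaki and Harayama [2] later treated corners by a cutoff. Zhao and Barnett [3] gave a convergent calculation of the Fredholm determinant for analytic boundaries.

Pisani estimated that the squared norm of his kernel grows like $k$, and with it the number of terms needed in the Fredholm series. He asked whether the norm could be made to decrease with energy. He also took Einstein–Brillouin–Keller (EBK) quantisation as the standard of computational effort to aim for.

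### 1.2 Numerical techniques and their cost

Discretising the boundary produces at least of order $k$ unknowns, so dense linear algebra costs $k^3$. For star-shaped domains, the scaling method of Vergini and Saraceno [4] and its rigorous counterpart by Barnett and Hassell [5] share this cost among about $k$ levels. They do not reduce the cost of a single level. Methods of this kind underlie current large computations for triangles [6, 7].

Structure in the matrix can help. Butterfly solvers for scattering have an observed cost of $k^{3/2}\log k$ [8]. Bogomolny [9] reduced the barrier billiard to a Cauchy-like matrix, for which $k^2$ operations suffice. Both approaches retain order $k$ unknowns. Far fewer are needed outside a convex polygon [10], where rays escape.

### 1.3 A role for the corners

A beam of angular width $h$ has width $1/(kh)$ and keeps its shape over a length $1/(kh^2)$. Until it meets a corner it is a piece of a free wave. We therefore divide phase space into such beams, each as long as the corners allow, and attach a few unknowns to each.

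Several ingredients are borrowed. Beams with these proportions are standard in wave parametrices [11]. Least squares approximation by packets near the energy shell appears in [12]. That a beam which forever avoids the corners is periodic was shown in [13] and applied to eigenfunctions in [14]. Section 2.2 uses the commutator argument familiar from the theorems of Bieberbach and Margulis. Long orbits of rational polygons are followed with the algorithms of [15–17].

### 1.4 Statement of problem

Let $\Omega$ be a fixed, bounded, connected Lipschitz polygon. It may be non-convex and may have holes. We assume its vertices can be obtained to $b$ bits in time polynomial in $b$. It is *rational* if the angle between any two sides is a rational multiple of $\pi$.

Let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $-\Delta$, and let $N(E)$ count those below $E=k^2$. Let $G(x_f,x_i;E)$ be the kernel of $(-\Delta-E)^{-1}$ at two fixed, distinct interior points.

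Glue two copies of $\Omega$ along their boundaries to form a closed, oriented, flat surface $X$. Let $\Sigma\subset X$ consist of the corners and the copies of $x_i,x_f$. Write $A$ for the Friedrichs extension of $-\Delta$ on $X$, and $R(z)=(A-z)^{-1}$. If $\iota$ exchanges the two copies, the Dirichlet problem is the restriction of $A$ to the range of $P=(1-\iota)/2$.

Fix $\varepsilon>0$ and $M>0$, and let $k$ be large. Let $\omega$ be an attainable exponent for matrix multiplication, such as $3$ or $2.38$ [18]. Our main result has two parts.

> **(I)** *For every polygon and $z=k^2+iy$, with $k^{-M}\le y\le k^5$, the Green's function satisfies an exact Fredholm equation*
> $$R=R_1+RK_1,\qquad \|K_1\|_{\rm tr}\le k^{-2M}.\tag{1.1}$$
> *The operator $R_1$ is explicit apart from the inverse of one positive definite matrix with $O(k^{2/3+\varepsilon})$ non-zero entries.*

> **(II)** *Put $\gamma=2/3$ for a rational polygon and $\gamma=2\omega/3$ for any other. Then $\lambda_n$ can be calculated to within $n^{-M}$ in $O(n^{\gamma/2+\varepsilon})$ bit operations. If $E$ is at least $k^{-M}$ from the spectrum, $O(k^{\gamma+\varepsilon})$ bit operations give $N(E)$ exactly and $G(x_f,x_i;E)$ to within $k^{-M}$. The algorithms are deterministic.*

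### 1.5 Conventions

Put $W=k^\delta$, with $\delta>0$ small and fixed. All losses will be of the form $W^C$ with an absolute exponent, so that finally $\delta$ is a small multiple of $\varepsilon$. Other constants $c,C$ may depend on the fixed data.

A quantity is *negligible* if it is $O(k^{-N})$ for every $N$, uniformly in $y$ and in all labels. We write $\approx$ for equality up to a negligible error. Polynomially bounded factors, and sums of polynomially many terms, preserve this relation. Two standard facts will be used repeatedly.

*Interpolation.* Suppose an operator $\mathcal E$ is negligible in norm and $A^4\mathcal E$ is polynomially bounded. Then $A^2\mathcal E$ is negligible, because $\|A^2u\|^2\le\|u\|\,\|A^4u\|$. Since $(1+A)^{-2}$ is trace class, $\mathcal E$ is also negligible in trace norm.

*Finite propagation speed.* Suppose $p(k^2s^2)$ decays in $s$, and its derivatives of each positive order are bounded in $L^1$ independently of $k$. Write $p(A)$ as a superposition of the operators $\cos t\sqrt A$. Times $|t|>cW/k$ then contribute negligibly, for any fixed $c>0$. Thus $p(A)f$ is concentrated in, and determined by, the $cW/k$-neighbourhood of the support of $f$.

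### 1.6 Outline of paper

Section 2 divides the classical phase space into cells and counts them. Section 3 derives (1.1) and expresses $G$ and $N$ through the finite matrix. Section 4 shows how its entries are calculated, and Section 5 how it is inverted. Section 6 discusses the result and its limitations.

## 2 Classical Phase Space: Corner-Based Cells

### 2.1 Boxes and nets

A phase point $\zeta$ is a point $x\in X\setminus\Sigma$ together with a unit tangent vector, which fixes Cartesian axes at $x$. Let $\pi_\zeta(\xi)$ be the end of the straight path from $x$ with displacement $\xi\in\mathbb R^2$. For a rigid motion $g=(\xi,\theta)$, obtain $\zeta g$ by carrying $\zeta$ parallel along this path and then turning through $\theta$.

On a convex neighbourhood of $0$ whose paths avoid $\Sigma$, the map $\pi_\zeta$ is a local isometry. There $(\zeta g)g'=\zeta(gg')$, and $d\xi\,d\theta$ is Liouville measure.

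At each *scale* $h=1,\frac12,\frac14,\dots$ put
$$w=\frac W{kh},\quad l=\frac W{kh^2},\quad \|\xi\|=\max\Big(\frac{|\xi_1|}l,\frac{|\xi_2|}w\Big),\quad |g|=\max\Big(\|\xi\|,\frac{|\theta|}h\Big).\tag{2.1}$$
Since $lh=w$, a rotation through $sh$ changes $\|\xi\|$ by a factor of at most $1+|s|$. Hence $|gg'|\le|g|+|g'|+|g||g'|$.

Let $d_h(\zeta)$ be the largest $d$ such that no path with $\|\xi\|<d$ meets $\Sigma$. We call this set of displacements the *free box* of $\zeta$. Clearly
$$\tfrac14d_{2h}\le d_h\le\tfrac12d_{2h},\qquad w\,d_h(\zeta)\le\operatorname{dist}(x,\Sigma).\tag{2.2}$$
A small motion $g$ changes $d_h$ by $O(|g|)(1+d_h)$.

Fix a small constant $r$. A *net* at scale $h$ is a set of phase points $\zeta_a$ with three properties:

* $\frac15\le d_h(\zeta_a)\le3$;
* every point of the *shell* $\{\frac14\le d_h\le2\}$ has the form $\zeta_ag$ with $|g|\le r$;
* no two distinct net points are related by a motion with $|g|\le r/4$.

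A maximal $r/2$-separated subset of the shell is an example. The net points at scales $h\le\frac12$ label our *cells*, and $h_a$ denotes the scale of cell $a$. By (2.2) a non-empty net has $w\le C$, so there are $O(\log k)$ scales.

### 2.2 Returns

A box may wrap around $X$ and overlap itself. Suppose $d_h(\zeta)\ge\frac1{10}$, and fix a small absolute constant $s_0$, with $r\ll s_0$. A *return* of $\zeta$ is a motion with $|g|\le s_0$ and $\zeta g=\zeta$. For such a motion $\pi_\zeta\circ g=\pi_\zeta$ wherever both sides are defined, since they are local isometries which agree to first order. The same holds for short products of returns and their inverses.

This identity cannot hold for two independent small translations. The image of the parallelogram they span would be both open and closed in $X$, yet would omit $\Sigma$.

The commutator of two returns is a translation. If it were non-zero, one of the two returns would have a non-zero angle, and conjugating by it would produce a second, independent translation. So all returns commute. They are therefore parallel translations, or rotations about a common centre.

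In either case they lie on a one-parameter group $g(s)$. While the angle is at most $h$, both $|g(s)|$ and the length of its displacement are proportional to $|s|$, up to absolute factors. Since $\pi_\zeta$ is locally injective, there is a least $s>0$ with $\zeta g(s)=\zeta$, unless the identity is the only return. Division with remainder now shows the following.

> *All returns of $\zeta$ are powers $\sigma^j$ of one motion. The size of $\sigma^j$, and the length of its displacement, are comparable to $|j|$ times those of $\sigma$.*

The displacement of $\sigma$ is a geodesic loop at $x$. Every such loop has length at least $c\operatorname{dist}(x,\Sigma)$, and hence at least $cw$.

### 2.3 Counting the cells

Let $n_h$ be the size of a net. We bound it in two ways.

**Counting from the corners.** Each net point is joined to some $v\in\Sigma$ by a path whose displacement $\xi_0$ lies on the edge of its free box. Carry its axes along this path. This gives an angle $\theta_0$ at $v$, defined modulo the cone angle once a branch of $\arg\xi_0$ is fixed.

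Classify the net points by $v$, by the quadrant of $\xi_0$, by $\xi_0$ to within $cr$ in norm, and by $\theta_0$ to within $crh$. There are $O(1/h)$ classes. Given two points of one class, draw the reversed path of the second in the free box of the first. It starts at $\xi_0$ and ends near the centre, so by convexity it stays inside. The two points are thus related by a motion of size $O(cr)$. For small $c$ they coincide, and so
$$n_h\le C/h.\tag{2.3}$$

**Counting by volume.** Let $m(\zeta)$ be the number of returns of $\zeta$. The boxes $|g|\le r/10$ about the net points have volume $c\,lwh=cw^2$. Their images in phase space are disjoint, and each covers a point $\zeta$ at most $m(\zeta)$ times. Hence
$$c\,n_hw^2\le\int_{d_h\ge1/10}m(\zeta)\,dx\,d\theta.\tag{2.4}$$

Fix $x$ and put $s_1=s_0/4$. Directions with no non-trivial return, or with $|\sigma|>s_1$, contribute $O(1)$ to $\int m\,d\theta$. For any other direction, $\sigma$ is a loop at $x$ of some length $\ell$, with $cw\le\ell\le l$. If the direction makes an angle $\phi$ with this loop, then
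$$m\le\frac C{|\sigma|}\le\frac{Cw}{\ell\,(h+|\sin\phi|)}.$$
One loop therefore contributes at most $C(w/\ell)\log k$.

Now take two loops $\sigma,\sigma'$ arising in this way, with lengths in $[L,2L]$ and initial directions within $s_1w/L$ of each other. Use axes for which $\sigma$ is the generator. The displacement of $\sigma'$ then has norm at most $4s_1$. Its angle of rotation does not depend on the axes and is at most $s_1h$. So $\sigma'$ is a return, and $\sigma'=\sigma^j$ with $j$ bounded.

It follows that there are $O(L/w)$ such loops with lengths in $[L,2L]$. Summing over dyadic $L$ gives $\int m\,d\theta\le C\log^2k$, and (2.4) becomes
$$n_h\le Cw^{-2}\log^2k.\tag{2.5}$$

Multiplying (2.5) by the square of (2.3) gives $n_h^3\le Ck^2W^{-2}\log^2k$. Also $l/w^2=k/W$. The powers of $W$ absorb all logarithms, so
$$\sum_hn_h\le Ck^{2/3},\qquad\sum_hn_h\,l\le Ck.\tag{2.6}$$

### 2.4 Partition of unity

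We call a function of $g$ *smooth on the scale $h$* if its derivatives in $(\xi_1/l,\xi_2/w,\theta/h)$ are bounded independently of $k$ and $h$. Let $b(g)\ge0$ be such a function, equal to $1$ for $|g|\le2r$ and to $0$ for $|g|\ge3r$. All our cutoffs are built from $e^{-1/s}$, so they are easy to evaluate.

Choose $m_a$ between the number of returns of $\zeta_a$ of size at most $r/4$ and the number of size at most $r/2$. At each scale put
$$b_a(\zeta)=\frac1{m_a}\sum_{g:\ \zeta_ag=\zeta}b(g),\qquad S=\sum_ab_a.\tag{2.7}$$
Any two motions in the first sum differ by a return, so by Section 2.2 it has $O(m_a)$ non-zero terms. If $\zeta=\zeta_ag$ with $|g|\le r$, at least $m_a$ of them equal $1$. Because the net is separated, only boundedly many $b_a$ are non-zero at any point. Thus $S$ is smooth on the scale $h$, and $S\ge1$ on the shell.

For $h\le\frac12$ define $\chi_h=0$ where $d_h\le1$ and $\chi_h=1$ where $d_h\ge2$. In between put $\chi_h=S^{-1}\sum'b_a$, summing over net points with $d_h(\zeta_a)\ge\frac32$. Borderline points may be assigned either way. The three definitions join smoothly.

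For $h=1$ put $\chi_1=1-\rho$. Here $\rho$ is a smooth function of $\operatorname{dist}(x,\Sigma)$, equal to $1$ up to $3W/2k$ and to $0$ beyond $2W/k$. This too vanishes where $d_1\le1$ and equals $1$ where $d_1\ge2$.

By (2.2), the difference $\chi_{2h}-\chi_h$ is supported in the shell at scale $h$, and $\chi_h=0$ for small enough $h$. The functions
$$\varphi_a(g)=\frac{b(g)}{m_a}\cdot\frac{\chi_{2h}-\chi_h}S(\zeta_ag)$$
are therefore smooth on the scale $h=h_a$, and by telescoping
$$\rho(x)+\sum_a\ \sum_{g:\ \zeta_ag=\zeta}\varphi_a(g)=1.\tag{2.8}$$
They vanish over points within $W/k$ of $\Sigma$.

### 2.5 Overlaps

Let $\pi_a$ be the restriction of $\pi_{\zeta_a}$ to $\|\xi\|<5r$. Write $\pi_a^*$ for pull-back, and $\pi_{a*}$ for its adjoint, which sums over preimages. Both commute with the Laplacian.

An *overlap* of cells $a,a'$ is a motion $\sigma$ such that $\pi_a\circ\sigma=\pi_{a'}$ on a non-empty open set. The equality then holds on the whole convex set where both sides are defined. Consequently
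$$\pi_a^*\pi_{a'*}\psi=\sum_\sigma\psi\circ\sigma^{-1}.\tag{2.9}$$
The maps $\pi_a$ are injective on discs of radius $c/k$. Distinct overlaps are therefore at least $k^{-3}$ apart, and there are only polynomially many.

An overlap is *aligned* if its angle is at most $C_0(h_a+h_{a'})$, where $C_0\ge1$ will be fixed below. Cells with an aligned overlap are *neighbours*.

Suppose $a,a'$ are neighbours with $h_{a'}\le h_a$, and consider a common point. With the axes of $a$ it has $d_{h_a}\le4$. With the axes of $a'$ it therefore has $d_{h_a}\le4(1+2C_0)$, while $d_{h_{a'}}\ge\frac16$. By (2.2),
$$h_a/h_{a'}\le24(1+2C_0).\tag{2.10}$$
It follows that $\zeta_{a'}=\zeta_a\sigma$ with $\|\sigma(0)\|\le Cr$, where $C$ is independent of $r$. Since the nets are separated, each cell has boundedly many neighbours.

The image of a net under $\iota$ is again a net, so all this applies equally to overlaps with mirror images. We count these as neighbours too.

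## 3 Cell-Based Approach: Non-Singular Integral Equations

### 3.1 Pre-integral equation

Fix a smooth $\beta$ with $0\le\beta\le1$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Define functions of the energy $\lambda$ by
$$\beta_h(\lambda)=\beta\Big(\frac{\lambda-E}{Eh^2}\Big),\qquad q_h=\frac{\beta_1-\beta_h}{\lambda-z},\qquad q_*=\frac{1-\beta_1}{\lambda-z}.$$
Let $\vartheta(\xi)$ be smooth on the scale of the cell, equal to $1$ for $\|\xi\|\le4r$ and supported in $\|\xi\|<5r$. For a function $p$ of the energy put
$$T_a[p](\xi',\xi)=\frac1{4\pi^2}\int e^{i\eta\cdot(\xi'-\xi)}\,p(|\eta|^2)\,\varphi_a(\xi,\arg\eta)\,d\eta,\qquad \operatorname{Op}_a[p]=\pi_{a*}\,\vartheta\,T_a[p]\,\pi_a^*.\tag{3.1}$$

These kernels stay inside their cells. With $h=h_a$, split $\beta_1-\beta_h$ into the pieces $\beta_{h'}-\beta_{h'/2}$, where $h<h'\le1$. In each piece substitute
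$$\eta=(k+kh'^2t_1,\ kh\,t_2).\tag{3.2}$$
For $p=\beta_h$ use $h'=h$. Then
$$|\eta|^2-E=k^2h'^2\big(2t_1+h'^2t_1^2+(h/h')^2t_2^2\big).$$
The amplitude thus has bounded support and bounded derivatives in $t$. Division by $|\eta|^2-z$ preserves this, uniformly in $y$ and apart from a factor $(kh')^{-2}$, because each piece vanishes near the energy shell.

The part of the phase which depends on $t$ is
$$W\big[(h'/h)^2\,t_1(\xi'-\xi)_1/l+t_2(\xi'-\xi)_2/w\big].$$
Integration by parts shows that the kernels for $p=\beta_1,\beta_h,q_h$, with all their derivatives, are negligible and rapidly decreasing once $\|\xi'-\xi\|\ge r/2$. The commutator of $\Delta$ with $\vartheta$ may therefore be dropped, and
$$(A-z)\operatorname{Op}_a[q_h]\approx\operatorname{Op}_a[\beta_1]-\operatorname{Op}_a[\beta_h].\tag{3.3}$$

Next we sum $\operatorname{Op}_a[\beta_1]$ over the cells. Fix the source point $x$, and regard each kernel as a function on the tangent plane at $x$, carried to $X$ along straight paths. Almost all such paths are defined, and this operation does not increase the $L^1$ norm. So the factors $\vartheta$ may be removed, at a negligible cost in $L^1$.

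By (2.8) the amplitudes then add up to $(1-\rho(x))\beta_1(|\eta|^2)$. By finite propagation speed this gives the kernel of $\beta_1(A)(1-\rho)$. The difference between the two original kernels is negligible in $L^1$ and polynomially bounded, hence negligible in $L^2$. Thus
$$\sum_a\operatorname{Op}_a[\beta_1]\approx\beta_1(A)(1-\rho).$$
Together with (3.3) this yields
$$(A-z)\,Q(z)\approx1-K,\tag{3.4}$$
where
$$Q(z)=q_*(A)+\sum_a\operatorname{Op}_a[q_{h_a}],\qquad K=\beta_1(A)\rho+\sum_a\operatorname{Op}_a[\beta_{h_a}].$$
By interpolation the error is negligible in trace norm. The same relation holds at $\bar z$.

Up to negligible terms, $q_*(A)$ and $\beta_1(A)$ see at most one corner at a time, so they are given by the wedge solution. We have reached $R\approx Q+RK$, in which only $RK$ is unknown.

### 3.2 Wave packets

With cell $a$ associate the boxes of wave vectors
$$\mathcal B_a(C)=\{\,|\eta_1-k|\le Ckh^2,\ |\eta_2|\le Ckh\,\}.$$
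Say that a function on the plane has *frequencies in* a set if its Fourier transform is negligible, and rapidly decreasing, outside that set. Since $kh^2=W/l$ and $kh=W/w$, multiplication by a cutoff smooth on the scale $h$ increases $C$ by an arbitrarily small fixed amount.

The *cell packets* are
$$\pi_{a*}\big[\vartheta(\xi)\,e^{ik\xi_1+ij_1\xi_1/l+ij_2\xi_2/w}\big],\qquad j\in\mathbb Z^2,\quad|j_1|,|j_2|\le C_1W.\tag{3.5}$$
Suppose $\psi$ is concentrated in $\|\xi\|\le4r$ and has frequencies in $\mathcal B_a(C_1)$. Expanding $e^{-ik\xi_1}\psi$ in a Fourier series shows that $\pi_{a*}\vartheta\psi$ is a combination of these packets, up to a negligible error. The coefficients are at most a polynomial factor times $\|\psi\|$.

About each point of $\Sigma$ take the disc of radius $5W/k$ in $X$. Let $e_j$ be its normalised Dirichlet eigenfunctions with eigenvalues $\Lambda_j\le2E$. They are Fourier–Bessel functions, $O(W^2)$ in number. Let $\rho_1$ be a radial cutoff equal to $1$ up to $3W/k$ and to $0$ beyond $4W/k$. The *corner packets* are $\rho e_j$ and $\rho_1e_j$. By finite propagation speed, for $p=\beta_1$ or $p=q_*\beta_1$,
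$$p(A)\rho f\approx\sum_jp(\Lambda_j)\,\langle f,\rho e_j\rangle\,\rho_1e_j.\tag{3.6}$$

Let $\Phi$ map a vector of coefficients to the corresponding combination of all packets. By (2.6) there are $D=O(W^2k^{2/3})$ of them.

The operator $T_a[\beta_{h_a}]$ and its adjoint produce only frequencies in $\mathcal B_a(\frac12)$. Expanding its kernel in both variables, and using (3.6), we get
$$K\approx\Phi Z\Phi^*.\tag{3.7}$$
The matrix $Z$ is polynomially bounded and block diagonal, with one block for each cell and each point of $\Sigma$.

### 3.3 Closing the equations

The essential point is that the same packets describe the unknown term. Let $\|f\|=1$ and $u=R(z)Kf$. The adjoint of (3.4) at $\bar z$ gives
$$u\approx K^*u+Q(\bar z)^*Kf.\tag{3.8}$$
The first term is a combination of packets by (3.7). We examine the second.

The operator $q_*(A)$ acts on the corner part of $Kf$ as in (3.6). On each cell part it acts, by finite propagation speed, as the Fourier multiplier $q_*(|\eta|^2)$. This leaves the frequencies unchanged and keeps the function concentrated in $\|\xi\|\le4r$.

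The remaining terms of $Q(\bar z)^*$ have the form $\pi_{a*}T_a^*\vartheta\pi_a^*$. By (3.1), the output of $T_a^*$ is supported in $\|\xi\|\le3r$. It annihilates frequencies with $|\arg\eta|>3rh_a$, and spreads the others no more than a smooth cutoff does. There are two kinds of input.

* *The part of $Kf$ from a cell $a'$.* Apply (2.9). Overlaps with angle exceeding $h_a+h_{a'}$ contribute negligibly. For the others, (2.10) holds with $C_0=1$. They therefore rotate $\mathcal B_{a'}(\frac12)$ into $\mathcal B_a(C)$, with $C$ absolute.
* *The corner part of $Kf$.* By (2.2) it meets only cells with $h_a\ge\frac1{24}$. There $\psi=\vartheta\pi_a^*(\rho_1e_j)$ is a solution of the Helmholtz equation times a cutoff varying over distances $W/k$. Each application of $\Delta+\Lambda_j$ differentiates the cutoff, and so costs only a factor $k^2/W$. Hence $\psi$ has frequencies in $|\eta|\le2k$. This set also lies in $\mathcal B_a(C)$, with $C$ absolute.

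Choose $C_1$ larger than these absolute constants. Then $u\approx\Phi c_0$ with $\|c_0\|\le k^C$. By interpolation we also have $(A-z)\Phi c_0\approx Kf$.

We can therefore find $u$ by least squares. Minimise
$$\|(A-z)\Phi c-\Phi Z\Phi^*f\|^2+\mu\|c\|^2,$$
where $\mu$ is a negative power of $k$. The minimiser solves the coupled equations
$$Hc=JZ\Phi^*f,\qquad H=[(A-z)\Phi]^*(A-z)\Phi+\mu,\qquad J=[(A-z)\Phi]^*\Phi.\tag{3.9}$$
Since $H\ge\mu$, the solution is unique and the condition number is polynomially bounded. Comparison with $c_0$ shows that the residual is at most $\sqrt\mu\,k^C$, plus a negligible amount.

Now define
$$R_1=Q+\Phi H^{-1}JZ\Phi^*,\qquad K_1=1-(A-z)R_1.\tag{3.10}$$
Then $R=R_1+RK_1$ exactly. By (3.4) and (3.7), $K_1$ differs negligibly in trace norm from the residual operator, whose rank is at most $D$. A sufficiently small power $\mu$ thus gives $\|K_1\|_{\rm tr}\le k^{-2M}$.

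It remains to see that the matrices are sparse. Fix $C_0$ so large that $\mathcal B_a(C_1+1)$ and $\mathcal B_{a'}(C_1+1)$ are disjoint after a relative rotation through more than $C_0(h_a+h_{a'})$. Then fix $r$ small. By (2.9) and Plancherel's theorem, only aligned overlaps contribute to $H$, $J$ and $\Pi=\Phi^*P\Phi$.

We delete all other contributions between cells. As $H\ge\mu$, this has a negligible effect. Corner packets meet only boundedly many cells, so each row retains $O(W^2)$ entries. This proves (I).

### 3.4 Values of the Green's function

Since $R\beta_1(A)=R-q_*(A)$, we have
$$R\,\beta_1(A)=\sum_a\operatorname{Op}_a[q_{h_a}]+\Phi H^{-1}JZ\Phi^*+RK_1.\tag{3.11}$$
By applying (I) with a larger $M$, we can make the last term smaller in trace norm than any prescribed power of $1/k$.

The Dirichlet Green's function is twice the kernel of $RP$. By finite propagation speed, the kernel of $q_*(A)$ is negligible between distinct fixed points.

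Let $\tilde\beta$ be a fixed smooth function of $\lambda/E$, equal to $1$ on the support of $\beta_1$ and vanishing for $\lambda\ge2E$. The function $\tilde\beta(A)\delta_{x_i}$ is concentrated within $W/k$ of $x_i$. Up to negligible errors it is annihilated by every $\operatorname{Op}_a$, as is its mirror image, and it equals
$$\Phi c_i=\sum_j\tilde\beta(\Lambda_j)\,\overline{e_j(x_i)}\,\rho e_j.$$
Define $c_f$ similarly. Then (3.11) gives, to any prescribed power of $1/k$,
$$G(x_f,x_i;z)=2\,c_f^*\,\Pi H^{-1}JZ\,\Pi\,c_i.\tag{3.12}$$
If $E$ is at least $k^{-M}$ from the spectrum, replacing $z$ by $E$ changes $G$ by $O(yk^{2M+C})$. So it suffices to take $y$ to be a small enough power of $k$.

### 3.5 Counting the levels

Define $F$ by
$$F(\lambda/E)=\mathbf 1_{\lambda<E}+\tfrac12\operatorname{sgn}(\lambda-E)\,\beta_1(\lambda),\qquad F(1)=\tfrac12.$$
The two jumps cancel. So $F$ is a fixed smooth function, equal to $1$ near $0$ and to $0$ for large arguments.

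For short times the wave trace of a polygon consists exactly of its area, perimeter and corner terms. This is the consequence of finite propagation speed and scaling on a wedge [19], and the coefficients are those of the heat trace [20]. Hence, with $\alpha$ running over the interior angles,
$$\sum_jF(\lambda_j/E)\approx\bar N:=\frac{|\Omega|E}{4\pi}\int_0^\infty F\,ds-\frac{|\partial\Omega|\sqrt E}{8\pi}\int_0^\infty\frac{F\,ds}{\sqrt s}+\sum_\alpha\frac{\pi^2-\alpha^2}{24\pi\alpha}.$$

Put $y_0=k^{-M-3}$ and
$$\mathcal N(E)=\bar N-\frac1\pi\int_{y_0}^{k^5}\operatorname{Re}\operatorname{Tr}\big[P\,R(E+iy)\,\beta_1(A)\big]\,dy.\tag{3.13}$$
A level $\lambda$ contributes $F(\lambda/E)-\frac12s(\lambda)\beta_1(\lambda)$ to $\mathcal N$, where
$$s(\lambda)=\frac2\pi\Big(\arctan\frac{k^5}{\lambda-E}-\arctan\frac{y_0}{\lambda-E}\Big).$$
If $|\lambda-E|\le k^{-M}$, the contribution lies in $[0,1]$. Otherwise it is $\mathbf 1_{\lambda<E}+O(k^{-3})$, and only $O(k^2)$ levels have a non-zero error. Therefore
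$$\#\{\lambda_j<E-k^{-M}\}-O(1/k)\le\mathcal N(E)\le\#\{\lambda_j\le E+k^{-M}\}+O(1/k).\tag{3.14}$$

The integrand in (3.13) is $\sum_j\beta_1(\lambda_j)(\lambda_j-E)/((\lambda_j-E)^2+y^2)$. It is analytic and $O(k^2/|y|)$ in the sector $|\arg y|\le\pi/4$. Gaussian quadrature on dyadic intervals therefore needs only $O(\log^2k)$ values of $y$. By (3.11), the trace at each of them is, to the required accuracy,
$$\sum_a\operatorname{Tr}\big(P\operatorname{Op}_a[q_{h_a}]\big)+\operatorname{Tr}\big(H^{-1}JZ\,\Pi\big).\tag{3.15}$$

## 4 Cell Kernel

We now calculate $H$, $J$, $Z$, $\Pi$ and the first sum in (3.15). The classical information required reduces to three queries about a phase point $\zeta$ at scale $h$.

1. Find $\zeta g$, for a given $g$ of bounded size.
2. Find $\min(d_h(\zeta),4)$, to a small fixed tolerance.
3. If $d_h(\zeta)\ge\frac1{10}$, find all $g$ with $\|\xi\|\le Cr$ and $|\theta|\le Ch$ for which $\zeta g$ is a net point of comparable scale, or its mirror image.

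Every threshold in Section 2 has room to spare, so coordinates with $O(\log k)$ bits suffice.

### 4.1 Classical data: general polygons

Fix a triangulation of $X$ with vertices in $\Sigma$. Since $w\le C$, a path or free box of bounded norm unfolds through $O(1+l)$ triangles. This answers the first query.

A box is free exactly when its axis meets neither $\Sigma$ nor any perpendicular segment, of length the half-width of the box, issuing from $\Sigma$. This is tested piece by piece along the axis, and answers the second query.

For the third, suppose first that $l\ge1$. Store the net points in a search tree, keyed by triangle, by direction in units of $h$, and by transverse offset in units of $w$. By separation each key holds boundedly many points. Each unfolded triangle requires boundedly many keys to be examined. If instead $l<1$, then $n_h\le C\sqrt k$ by (2.3), and we examine all net points of comparable scale.

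By (2.6), one query for every cell costs $O(k)$ in total, up to logarithms.

### 4.2 Classical data: rational polygons

Reflections in the sides now generate a finite group acting on directions. The direction of $\zeta$ modulo this group is a point $\bar\theta(\zeta)$ of an interval. It is unchanged by parallel transport and by $\iota$.

Restricting $\bar\theta$ to a range of length $O(h)$ confines the angle $\theta_0$ of Section 2.3 to boundedly many such ranges. The argument for (2.3) therefore gives the following.

> *At scale $h$, any range of $\bar\theta$ of length $O(h)$ contains boundedly many net points.*

The third query thus has boundedly many candidates, which we find by keeping the nets sorted by $\bar\theta$.

Pass to the finite unfolding of $\Omega$, a translation surface [21]. Through each copy of a candidate draw a segment of half-length $Crw$, perpendicular to the direction of $\zeta$. It is embedded, because loops have length at least $cw$. The motions we seek correspond to crossings of this segment by the axis of $\zeta$.

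Motions with the same angle differ by returns which are translations. By Section 2.2 their displacements form an arithmetic progression, determined by its first two terms. We return the answer to the third query in this compressed form.

All three queries now reduce to one task. We must follow a straight orbit for a given length $O(k)$, or until it first hits one of boundedly many segments of bounded length. For this we use two published results about a bijection of $\{1,\dots,N\}$ which is a translation on each of boundedly many intervals.

* Any iterate of a given point can be calculated in time polynomial in the number of bits of the input [17]. This rests on the tracing algorithm of [16].
* Delete boundedly many subintervals from the domain, and give the points integer vector weights which are constant on each of boundedly many intervals. The total weights of the resulting orbits can be calculated in polynomial time. This is the weighted orbit counting algorithm of [15].

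To apply them, round the edge vectors of the triangulation to $O(\log k)$ bits, preserving the linear relations which close the triangles. Round the remaining data too. This deforms the surface by a piecewise affine map whose derivative is $1+O(k^{-B})$, with $B$ as large as we please. Displacements along our paths change by only $O(k^{1-B})$.

Take the edges and the given segments as a Poincaré section. In transverse coordinates the return map is an exchange of boundedly many integer intervals, with $\log N=O(\log k)$. Cut the orbit before its starting point, and again at the target or at a specified iterate. Mark the starting point with one component of the weight. The second result then gives the number of visits to each interval, and hence the end point and the distance travelled. Whole periods of a closed orbit are handled by division, and a prescribed distance by bisection on the number of iterates.

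> *For a rational polygon, each query costs a fixed power of $\log k$.*

### 4.3 Constructing the nets

The net at $h=1$ lies within $O(W/k)$ of $\Sigma$ and is written down directly. Suppose the net at scale $2h$ is known, and let $\zeta$ lie in the shell at scale $h$. Then $\frac12\le d_{2h}(\zeta)\le8$.

If $d_{2h}(\zeta)>2$, move from $\zeta$ towards a point of $\Sigma$ on the edge of its free box, until $d_{2h}=1$. Otherwise do not move. In either case we reach the shell at scale $2h$, and a nearby net point $\zeta_a$ lies well inside that free box. Hence $\zeta=\zeta_ag$ with $|g|\le C$. By convexity, nearby motions give nearby phase points.

Apply a fixed fine grid of motions to every old net point, discarding paths which hit $\Sigma$. The resulting candidates come within $r/4$ of every point of the new shell. Use the second query to keep those close to the shell in clearance $d_h$. Then use the third to thin them, one at a time, at separation $r/2$. This produces a net, using boundedly many queries per old net point.

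### 4.4 Quadrature

Consider an entry of $H$, $J$ or $\Pi$ between two cells. By (2.9) it is a sum, over aligned overlaps, of integrals in $\xi$. If $\sigma_0$ is the linear part of $\sigma$, then throughout the cell
$$\big((\sigma_0-1)\xi\big)_1=O(W/k),\qquad\big((\sigma_0-1)\xi\big)_2=O(w).\tag{4.1}$$
For overlaps with a mirror image we include in $\sigma_0$ the reflection $\xi_2\mapsto-\xi_2$, and (4.1) still holds. So the only large part of the phase is the constant $\pm k\sigma(0)_1$.

Similarly, $\operatorname{Tr}(P\operatorname{Op}_a[q_h])$ is a sum of terms $\pm\frac12\int T_a[q_h](\sigma\xi,\xi)\,d\xi$, over overlaps of $a$ with itself and with its mirror image. If $\sigma$ is not aligned, the phase has $\xi$-gradient at least $ckh$, and the term is negligible.

If $\sigma$ is aligned, split $q_h$ as in (3.2) and put $l'=W/(kh'^2)$. Integration by parts in $t_1$ shows that a piece is negligible unless $|\sigma(0)_1|\le Cl'$. In that range (4.1) shows that the phase is $k\sigma(0)_1+O(W)$.

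In both cases, up to a polynomial factor, an overlap contributes
$$e^{\pm ik\sigma(0)_1}\,\Psi(v),\qquad v=\big(\sigma(0)_1/l',\ \sigma(0)_2/w\big),\tag{4.2}$$
where $l'=l$ for the matrix entries. The function $\Psi$, which also depends on $\sigma_0$, is negligible outside a bounded set. It is the integral, in at most four variables, of a compactly supported function whose derivatives of order $j$, including those in $v$, are $O(W^j)$. The trapezoidal rule with step $W^{-2}$ evaluates it with negligible error.

For a general polygon we add the terms (4.2) one by one, as the third query lists them. For a rational polygon there can be too many terms for this, but they fall into boundedly many sums
$$\sum_j\Psi(v_0+jv_1)\,e^{ij\phi},\qquad|\phi|\le\pi.$$
If $|v_1|\ge W^{-3}$ there are $O(W^3)$ terms. Otherwise we use Poisson summation. Every term is then negligible except
$$\frac1{|v_1|}\int\Psi\Big(v_0+s\frac{v_1}{|v_1|}\Big)\,e^{is\phi/|v_1|}\,ds.$$
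This too is negligible unless $|\phi|\le W^2|v_1|$. In that case the trapezoidal rule with step $W^{-3}$ applies.

The sums (2.7) are of the same kind, with $\phi=0$. So each value of $\varphi_a$ needs boundedly many queries. The cell blocks of $Z$ are Fourier coefficients of (3.1), and are found by the same quadrature.

Finally, the corner packets involve $O(W^2)$ Bessel functions of argument $O(W)$. Their values and zeros follow from the power series, at a cost $W^C$. Their inner products are integrals over discs of radius $O(W/k)$. Composite Gauss rules in polar coordinates, graded geometrically towards the centre, evaluate these with $W^C$ nodes.

> *All the data in (3.12) and (3.15) can be calculated, to any prescribed power of $1/k$, in $O(W^Ck)$ bit operations for a general polygon and $O(W^Ck^{2/3})$ for a rational one.*

## 5 Computational Effort

Both (3.12) and (3.15) require a number of the form $\operatorname{Tr}(H^{-1}Y)$. For counting, $Y=JZ\Pi$, which links only neighbours of neighbours. For the Green's function, $Y=JZ\Pi c_ic_f^*\Pi$, which involves only the corner packets and boundedly many cells.

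### 5.1 General polygons

The matrix $H$ is positive definite, with polynomially bounded condition number. Newton's iteration $V\mapsto V(2-HV)$, started from a small multiple of the identity, inverts it in $O(\log k)$ steps using $O(\log k)$ bits. Up to logarithms the cost is $D^\omega=O(W^Ck^{2\omega/3})$. This exceeds the cost of setting up the equations.

### 5.2 Rational polygons

Neighbouring cells have values of $\bar\theta$ differing by $O(h_a+h_{a'})$. Give each unknown of cell $a$ the interval
$$[\,\bar\theta(\zeta_a)-Ch_a,\ \bar\theta(\zeta_a)+Ch_a\,].$$
Give the whole range of $\bar\theta$ to the corner packets, and to the boundedly many cells which meet them. For large $C$, unknowns coupled by $H$ or $Y$ have intersecting intervals. By Section 4.2, any point lies in the intervals of only $O(W^2\log k)$ unknowns.

Apply Gaussian elimination to $H+tY$, taking the unknowns in order of their right end points. When an unknown is eliminated, every remaining unknown coupled to it has an interval containing that end point. These intervals already intersect one another, so the pattern of couplings is preserved. Each step costs $O(W^4\log^2k)$ arithmetic operations.

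Take $t$ to be a sufficiently small power of $k$. The Hermitian part of $H+tY$ is then at least $\mu/2$, and the same is true of all its Schur complements. No pivoting is needed, and all intermediate entries are polynomially bounded. Rounding to $O(\log k)$ bits amounts to a harmless perturbation of the original entries.

The product of the pivots is the determinant, and
$$\frac1t\Big(\frac{\det(H+tY)}{\det H}-1\Big)=\operatorname{Tr}(H^{-1}Y)+O(tk^C).$$
The trace is thus obtained in $O(W^Ck^{2/3})$ bit operations.

### 5.3 The $n$-th level

We can now calculate $G$, and $\mathcal N(E)$ to within $\frac14$, in $O(k^{\gamma+\varepsilon})$ operations. If $E$ is at least $k^{-M}$ from the spectrum, (3.14) with $M+1$ in place of $M$ shows that rounding $\mathcal N(E)$ gives $N(E)$.

For arbitrary $E$, compare the calculated value with $n-\frac12$. If it is larger, (3.14) gives $\lambda_n\le E+k^{-M}$. If not, it gives $\lambda_n\ge E-k^{-M}$. These conclusions hold however closely the levels cluster.

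Weyl's law places $\lambda_n$ between $cn$ and $Cn$, so $k$ is comparable to $\sqrt n$. After enlarging $M$, $O(\log n)$ bisections locate $\lambda_n$ to the required accuracy. This completes the proof of (II).

The table compares the effort for one level, using ordinary matrix multiplication.

| Method | Domains | Unknowns | Effort |
|---|---|---|---|
| Wedge-based equations [1] | triangles | $k$ | $k^3$ |
| Scaling methods [4, 5] | star-shaped | $k$ | $k^3$, shared by about $k$ levels |
| This paper | all polygons | $k^{2/3+\varepsilon}$ | $k^{2+\varepsilon}$ |
| This paper | rational polygons | $k^{2/3+\varepsilon}$ | $k^{2/3+\varepsilon}$ |

With $\omega=2.38$, the first entry in the last column becomes $k^{2.38}$ and the third becomes $k^{1.59}$.

## 6 Discussion

### 6.1 Improving convergence

Equation (1.1) has the property Pisani asked for: its kernel decreases with energy. This does not conflict with his estimate for the wedge kernel. The information about individual levels has moved from the Fredholm series into the matrix $H$. The gain lies in the small size and sparsity of that matrix.

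### 6.2 Comparison with EBK quantisation

For a rectangle, EBK quantisation gives a level at once from its quantum numbers. Finding the $n$-th level still requires a count of lattice points in an ellipse. Counting row by row takes about $k$ steps. A Farey dissection in the manner of Voronoi and Sierpiński reduces this to about $k^{2/3}$; see [22] for the corresponding algorithm for the hyperbola.

Result (II) reaches the same exponent for every rational polygon, although in general such a billiard has diffracting corners and no quantum numbers. We have not shown that this exponent is optimal.

### 6.3 Limitations

Our bounds are asymptotic, and the constants in the proof are large. We report no numerical calculations and make no claim about the energy at which the method would become competitive.

For irrational polygons, including the 3-4-5 triangle studied in [1], there is no conserved direction by which to order the unknowns. The matrix is still sparse, but Section 5.1 makes no use of this. A faster solver for such sparse systems would improve the general exponent directly.

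Straight sides are essential. Reflection from a curved wall changes the angular width of a beam, so the construction does not extend to smooth billiards.
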